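\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmk}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}

\title{Non-uniqueness in travel time tomography\\ for non-trapping isotropic media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The inverse kinematic problem asks whether a wave speed in a ball of $\R^d$ is determined by the travel times, exit points and exit directions of all its rays. The classical obstruction is the presence of trapped rays. We show that for every $d\ge3$ uniqueness fails without trapping, and even locally. There is a smooth non-trapping wave speed, equal to $1$ near the boundary, every $C^\infty$ neighborhood of which contains two different non-trapping speeds with the same lens relation. Thus lens rigidity of non-trapping manifolds with strictly convex boundary fails within the conformal class of the Euclidean metric. The main tool is an isotropic waveguide in which a dense group of Hamiltonian transformations of rays is realized exactly.
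\end{abstract}

\section{Introduction and statement of the main result}

Let $M$ be the closed unit ball of $\R^d$ and $e$ the Euclidean metric. A \emph{wave speed} is a positive function $c\in C^\infty(\R^d)$ which equals $1$ outside a compact subset of the interior of $M$. Its \emph{rays} are the unit speed geodesics of $c^{-2}e$, and $c$ is \emph{non-trapping} if every ray leaves $M$. Let $S_-\p M$ be the set of inward unit vectors at $\p M$. If $c$ is non-trapping, the ray issued from $(x,\xi)\in S_-\p M$ has a travel time $L(c)(x,\xi)$ and an exit vector $\Sigma(c)(x,\xi)$. The pair $(\Sigma(c),L(c))$ is the \emph{lens relation} of $c$.

Travel time tomography, or the inverse kinematic problem, is the problem of recovering $c$ from its lens relation. It is the isotropic case of the lens rigidity problem, and it is the case from which the subject grew. Herglotz \cite{He} and Wiechert and Zoeppritz \cite{WZ} solved it for radial speeds under a monotonicity condition, which for such speeds is equivalent to non-trapping. Without that condition uniqueness is lost \cite{GM}. The Riemannian counterexamples of Croke \cite{C91} and of Croke and Kleiner \cite{CK} also have trapped geodesics; see \cite{C14}. The lens rigidity problem is therefore usually posed for non-trapping metrics \cite{BZ17}.

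The positive results in dimension $d\ge3$ need further assumptions. Mukhometov and Romanov \cite{MR} proved uniqueness for simple speeds, which have no conjugate points. Stefanov, Uhlmann and Vasy proved it under a strictly convex foliation condition, first in a conformal class \cite{SUV16} and then in general \cite{SUV21}. Amar \cite{Am} and Lam \cite{La} recently showed that even simple manifolds can violate that condition. There are results for analytic metrics \cite{Va}, and near generic metrics with enough geodesics free of conjugate points \cite{SU09}. Bao and Zhang obtained Lipschitz stability, modulo a finite dimensional space, near non-trapping speeds \cite{BZ14} and metrics \cite{BZ17} whose conjugate points satisfy a fold condition. This leaves the question of whether non-trapping alone suffices, at least for isotropic media and at least locally.

Our main result gives a negative answer. It is proved in Section \ref{sec-final}.

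\begin{thm}\label{main}
Let $d\ge3$. There exist a non-trapping wave speed $c_0$ and non-trapping wave speeds $c_1^s,c_2^s$, $0<s\le1$, such that $c_1^s\to c_0$ and $c_2^s\to c_0$ in $C^\infty$ as $s\to0$, and for every $s$
\[
c_1^s\neq c_2^s,\qquad \Sigma(c_1^s)=\Sigma(c_2^s),\qquad L(c_1^s)=L(c_2^s).
\]
\end{thm}

\begin{rmk}
By Liouville's theorem, a conformal diffeomorphism of $M$ fixing $\p M$ is the identity. So the two metrics are not related by the natural gauge, and the foliation condition of \cite{SUV16,SUV21} cannot be weakened to non-trapping. Moreover, in no $C^\infty$ neighborhood of $c_0$ can the difference of two speeds be bounded by a modulus of continuity of the difference of their lens relations.
\end{rmk}

\begin{rmk}
By the Maupertuis principle, the compactly supported potentials $\frac12(1-(c_i^s)^{-2})$, $i=1,2$, send each incoming line to the same outgoing line at the energy $\frac12$. This energy is non-trapping and exceeds both potentials.
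\end{rmk}

\begin{rmk}
The common lens relation may depend on $s$, so we do not claim a deformation with constant lens relation. Our speeds have a large contrast. The construction does not apply when $d=2$.
\end{rmk}

We now describe the approach. The medium contains a long thin tube closed by two reflecting caps. The two speeds differ only in finitely many tiny balls inside the caps, and every ray through a ball is funnelled into the tube. Weak lenses in the tube transform the rays passing from one cap to the other. Commutators of lenses act on a compact set of rays only, and they generate a group which allows both approximation and exact cutoffs. We use this group to send each ray through a ball to a partner ball.

One pair of balls takes care of the rays near the axis. The other directions are treated in $d-1$ steps. Suppose that two configurations have scattering maps $S_1$ and $S_2$. We follow each by a copy of the other, and insert $S_1^{-1}$ in between. On a new set of directions the two outcomes then agree, since
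\begin{equation}\label{swap}
S_2S_1^{-1}S_1=S_1S_1^{-1}S_2 .
\end{equation}
Trapping is excluded by a momentum which increases, on average, along every ray.

Isotropy creates two difficulties. The natural tube, an unrolled neighborhood of a great circle, does not embed conformally in $\R^d$. We repair this with joints which change the conformal structure and are invisible to the rays near the axis. We also need to rotate some rays exactly while leaving others fixed. This is done by mirrors with a separable conformal factor.

Several ingredients are classical. The lenses come from Abel inversion, as in \cite{He} and in the theory of Zoll surfaces \cite{Be}. Fragmentation and displacement by commutators are standard for diffeomorphism groups \cite{Ba}. A density theorem related to Lemma \ref{dense}, for billiard reflections, is due to Glutsyuk \cite{Gl}. Repeated doubling is the usual way to build functions invisible from finitely many directions. Monotone momenta are a familiar way to exclude trapping; see for instance \cite{La}.

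Section \ref{sec-pre} contains notation and the two optical elements. In Section \ref{sec-tube} we build the tube and prove the momentum inequality. Section \ref{sec-group} studies the transformations realized in the tube. The balls are paired in Section \ref{sec-pair}, and the proof is completed in Section \ref{sec-final}.

\section{Preliminaries}\label{sec-pre}

\subsection{Notations}

Put $n=d-1\ge2$, and let $o,e_0,\dots,e_n$ be an orthonormal basis of $\R^{d+1}$. On $S^d$ we use polar coordinates $(t,y)\mapsto\cos t\,o+\sin t\,y$, $y\in S^n$. Let $\gamma_0(t)=\cos t\,o+\sin t\,e_0$.

The oriented great circles form a symplectic manifold of dimension $2n$. A circle not contained in the equator $t=\pi/2$ is identified with its position and tangential momentum $(y,p)\in T^*S^n$ at the point where it crosses the equator with $\dot t>0$. We write $y_j=\langle y,e_j\rangle$, and $|y|$ for the distance from $y$ to $e_0$. The momentum of $Y\in\mathfrak{so}(d+1)$ is $p_Y$. The generator which rotates $e_0$ towards $e_j$ is $Z_j$, and $p_j=p_{Z_j}$. Set
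\[
\rho(y,p)=(y,-p),\qquad w^*=\rho w^{-1}\rho .
\]
If a device transforms the rays crossing it in one direction by $w$, it transforms those crossing it in the other direction by $w^*$.

The time one map of a Hamiltonian $H$ is $\exp H$. For $q\in S^d$ let $u_q(\gamma)=\sin^2\operatorname{dist}(q,\gamma)$. A \emph{twist about $q$} is a map $\exp k(u_q)$, where $k$ is smooth on $[0,1]$ and supported in $[0,10^{-2}]$. Since $u_o=|p|^2$, a twist about $o$ advances $(y,p)$ along the geodesic flow of $S^n$ by the \emph{angle} $\frac{d}{d\mu}k(\mu^2)$, where $\mu=|p|$. Such a twist satisfies $w^*=w$.

An \emph{isotopy} $w_s$ is a continuous, piecewise smooth Hamiltonian isotopy starting at the identity, taken together with its Hamiltonian $H_s$. The product $w_sw_s'$ has Hamiltonian $H_s+H'_s\circ w_s^{-1}$. The words ``support'', ``trivial'' and ``agree'' refer to Hamiltonians as well as maps. In a list of parameters, $a\gg b$ means that $b$ is chosen sufficiently small in terms of $a$ and all earlier parameters.

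\subsection{Radial lenses}

Along a geodesic of $b(t)^2dt^2+\sin^2t\,g_{S^n}$ with angular momentum $\mu$, the angular variable runs along a great circle, with arc length element
\begin{equation}\label{clairaut}
\frac{\mu\,b(t)\,|dt|}{\sin t\sqrt{\sin^2t-\mu^2}} .
\end{equation}
The metric becomes conformal to the round one after the substitution
\begin{equation}\label{conf}
d\tilde t/\sin\tilde t=b(t)\,dt/\sin t .
\end{equation}

\begin{lem}\label{lens}
Let $k$ be supported in $[0,\epsilon]$, $\epsilon\le10^{-2}$, and put
\[
F(v)=-\frac2\pi\int_v^1\frac{k''(u)\,du}{\sqrt{u-v}},\qquad b(t)=1+\sin^2t\,\cos t\,F(\sin^2t),\quad 0\le t\le\pi/2 .
\]
If $b>0$, there is a conformal change of the round metric, supported in the ball of radius $\arcsin\sqrt\epsilon$ about $q$, which transforms the great circles crossing it by $\exp k(u_q)$. The conformal factor depends continuously on $k$ in $C^\infty$. For small $k$ it is $1+O(\|k\|_{C^{10}})$ in $C^2$.
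\end{lem}

\begin{proof}
Use $b$ in polar coordinates about $q$. The metric is smooth at $q$. By (\ref{clairaut}), a geodesic sweeps the additional angle $\mu\int_{\mu^2}^1F(v)(v-\mu^2)^{-1/2}dv$. By Abel's formula this equals $2\mu k'(\mu^2)$. Now apply (\ref{conf}), with $\tilde t=t$ outside the ball.
\end{proof}

\subsection{Wedge mirrors}

Let $Y$ generate the unit speed rotation of one plane. Away from its axis, the round metric is a warped product $g_N+|Y|^2d\varphi^2$ with $Y=\p_\varphi$.

\begin{lem}\label{mirror}
Let $0<\mu_0<1/4$. There is a smooth function $W(\varphi)$, vanishing for $\varphi\le0$, with the following property. Multiply the round metric by $1-W(\varphi)|Y|^{-2}$, where this is positive. Then a great circle entering $\varphi>0$ with $p_Y$ near $\mu_0$ leaves as its mirror image in a fixed hyperplane $\varphi=\varphi_0$. The depth of penetration and $\varphi_0$ can be taken arbitrarily small. For small $k$, a change of $W$ of size $O(\|k\|_{C^{10}})$ in $C^2$, continuous in $k$, composes this reflection with $\exp k(p_Y)$.
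\end{lem}

\begin{proof}
The rays are the characteristics of $|\xi_N|^2+(\xi_\varphi^2+W)|Y|^{-2}=1$. The quantity $\mu^2=\xi_\varphi^2+W$ is conserved, and the motion in $N$ is that of the incoming circle. Let $W$ be increasing for $\varphi>0$, with inverse function $\psi$. Solving the one dimensional motion in $\varphi$, we find that the outgoing circle is the mirror image of the incoming one in $\varphi=\varphi_*(\mu)$, where
\[
\varphi_*(\mu)=\int_0^1\frac{\mu^2\psi'(\mu^2v)}{\sqrt{1-v}}\,dv,\qquad\text{or equivalently}\qquad
\psi(v)=\frac2\pi\int_0^{\pi/2}\varphi_*(\sqrt v\sin\vartheta)\,d\vartheta .
\]
Start with $W=e^{-\epsilon/\varphi}$. The first formula shows that $\varphi_*'>0$ on $(0,1)$. Modify $\varphi_*$ for $\mu\ge\mu_0/2$ so that it is nondecreasing, and constant near $\mu_0$. The second formula gives a new $\psi$, unchanged near $0$, with $\psi'>0$. Its inverse is the required $W$, and $\epsilon$ controls the depth. Finally, a small change of $\varphi_*$ near $\mu_0$ composes the reflection with a rotation by twice that change. This is a map $\exp k(p_Y)$ with arbitrary small $k'$.
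\end{proof}

\section{An isotropic waveguide}\label{sec-tube}

\subsection{The relay}

Start with the universal cover of a thin tubular neighborhood of $\gamma_0$. Its axis is parametrized by $t\in\R$, and the nearby geodesics are lifts of great circles. A \emph{joint} replaces a piece of length less than $1/10$ by another conformally flat piece, in such a way that every great circle near $\gamma_0$ leaves it as the same great circle. We use two kinds.

\emph{Dilating joints.} Take polar coordinates about a point $q$ of the axis. On the forward side of $q$ only, insert a factor $b\ge1$, with $b-1$ supported in $(1/100,1/50)$ and $\int(b-1)\,dt/\sin t=\log20$. By (\ref{clairaut}) this acts near $\gamma_0$ as $\exp k(u_q)$ for some smooth $k$ with $k(0)=0$. Cancel it by the lens of Lemma \ref{lens} for the function $-k$, cut off at the scale $u\sim\epsilon$. That lens has $b=1+O(\sqrt\epsilon)$, so it exists for small $\epsilon$. We put such a joint at each $t\in\frac\pi2+\frac{2\pi}3\mathbb Z$.

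\emph{Reflecting joints.} Choose generators $Y_1,\dots,Y_{N_0}$ of unit speed plane rotations, close to $\pm Z_1$, with $p_{Y_i}(\gamma_0)>0$. We require that they span $\mathfrak{so}(d+1)$, which is possible because an open set of the Grassmannian of planes lies in no hyperplane. Enlarging the list, we also require that $\rho$ permute the functions $p_{Y_i}$. At $t=\frac{3\pi}2+2\pi i$ insert the mirror of Lemma \ref{mirror} for $Y_i$ and $\mu_0=p_{Y_i}(\gamma_0)$. Attach the rest of the tube by the reflection in $\varphi=\varphi_0$. Repeat this pattern with \emph{period} $2\pi(N_0+1)$.

The resulting manifold is called the \emph{relay}.

\begin{lem}\label{embed}
If the $Y_i$ are close enough to $\pm Z_1$ and the mirrors are shallow enough, a periodic neighborhood of the axis of the relay embeds conformally in $\R^d$.
\end{lem}

\begin{proof}
The relay is simply connected and conformally flat, so it has a developing map to $S^d$. Omit the reflecting joints at first. Then the axis develops monotonically along $\gamma_0$. Use the coordinate $\xi=\tan\frac12(t-\frac\pi2)$ on $\gamma_0$. By (\ref{conf}), the stretch between the centers of two consecutive joints covers $[0,20\sqrt3]$, and the shift by $2\pi/3$ acts as
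\[
\xi\mapsto20\,\frac{\xi+\sqrt3}{1-\sqrt3\,\xi}.
\]
This map has two distinct fixed points, both negative. Send them to $0$ and $\infty$ in $\R^d\cup\{\infty\}$. The shift becomes a dilation, and the axis is mapped bijectively onto a half-line.

Now restore the reflecting joints. As $Y_i\to\pm Z_1$ and the mirrors become shallow, one period of the developed axis converges in $C^1$ to the previous one. The holonomy converges to the previous one composed with reflections fixing $\gamma_0$ pointwise. So in a nearby conformal chart the holonomy is a linear similarity of ratio different from $1$, and the distance to the origin is strictly monotone along the axis. The axis is therefore an embedded closed curve in the quotient of $\R^d\setminus0$ by the holonomy, and a thin neighborhood of it embeds.
\end{proof}

\subsection{Blocks and the associated wave speed}\label{sec-speed}

Let $B\Subset B'$ be $\rho$-invariant balls of great circles centered at $\gamma_0$. We choose parameters in the order
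\begin{equation}\label{order}
1\gg\eta\gg\varrho_0\gg\varrho_1\gg\varrho_2\gg\rad B'\gg\varrho_3\gg\rad B\gg\delta\gg\varrho_4\gg\epsilon_0 .
\end{equation}

\begin{definition}
A \emph{letter} is a twist $\exp k(u_q)$ or a map $\exp k(p_{Y_i})$. Its \emph{size} is $\|k\|_{C^{10}}$. A \emph{block} is a product of letters, of total size less than $\epsilon_0$, which is the identity on a neighborhood of $\overline{B'}\setminus B$. The group of diffeomorphisms of $B$ generated by the blocks is denoted by $G$.
\end{definition}

Note that $\rho G\rho=G$. Let $\Psi$ be a product of blocks. Let $r_1>0$ be small, and let $0<b\le1$ be smooth, with $b(t)=1$ for $t\ge1/3$. We associate a wave speed with these data in four steps.

\medskip
Step 1. Take the part $0<t<t_*$ of the relay, where $t_*-\pi$ is a large multiple of the period. Its two ends are round and are mirror images of each other. We describe the left end, and treat the right end symmetrically. In polar coordinates about $o$, replace the metric for $t\le1/2$ by $b(t)^2dt^2+\sin^2t\,g_{S^n}$. This is the left \emph{cap}. By (\ref{conf}) it is conformal to a part of the piece it replaces.

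Leave the first period empty. Give each block a run of consecutive periods, one for each letter and one more at each end. In each of the two end periods, call the interval corresponding to $[1/2,3/4]$ a \emph{waist}. A letter $\exp k(p_{Y_i})$ is installed by adjusting a mirror. A twist is installed as a lens in the first turn of its period, centered at $q$ or at $-q$. Both centers give the same twist, and one of them is about $\pi/6$ or more away from every joint.

\medskip
Step 2. The normal Jacobi fields along the axis of the relay are periodic and form a space of dimension $2n$. Those which vanish somewhere form a set of dimension at most $n+1<2n$. Hence there is one, $J$, without zeros, which on all round parts is the restriction of one Killing field $Z_1+Z'$ of $S^d$, with $|Z'|\le\eta$.

Define a vector field $Z$ near the axis as follows. For $t\le1$ let $Z=Z_1$. On the round parts of $[5/4,t_*-5/4]$ let $Z=Z_1+Z'$. On the \emph{switch} $1\le t\le5/4$ let
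\[
Z=Z_1+\beta(t)Z'-\beta'(t)\langle Z',x\rangle\p_t ,
\]
where $\beta$ passes from $0$ to $1$ and $x$ is the normal Fermi coordinate. In the joints, let $Z$ extend $J$ periodically, with skew covariant derivative along the axis.

Now choose coordinates $(t,x)$, $x\in\R^n$, in which the axis is $x=0$ and $Z=\p_{x_1}$. We take them polar for $t\le1$, with bounds independent of $t_*$, and on $[1/2,4/3]$ with bounds independent of $\eta$. The \emph{amplitude} of a unit vector $v=(\dot t,\dot x)$ is $a=|x|+|\dot x|$. For the metric $g'$ without letters, $Z$ is a Killing field outside the switches and joints, and
\begin{equation}\label{error}
|\mathcal L_Zg'(v,v)|\lesssim\eta|x|\ \text{ in a switch},\qquad
|\mathcal L_Zg'(v,v)|\lesssim a|x|\ \text{ in a joint}.
\end{equation}
Indeed, $\mathcal L_Zg'$ vanishes on the axis. In a joint, the Jacobi equation says that $\mathcal L_Zg'(\p_t,\p_t)$ vanishes there to second order.

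\medskip
Step 3. Cut off the conformal factors of the letters so that they are supported in $|x|\le\varrho_0/2$. Let $\varrho(t)$ equal $\varrho_1$ on the switches and joints, $\varrho_3$ on the waists, $\varrho_4$ for $t\le3/4$, and $\varrho_2$ elsewhere. The transitions are monotone, have length $1/100$, and satisfy $|\varrho'|\le1$. Multiply the metric by $e^{2V}$, where
\[
V=x_1\Big(\Lambda(t)\,|x|\,\chi\big(|x|/\varrho(t)\big)+\psi(t)\Big).
\]
Here $\chi$ is nondecreasing, vanishes exactly on $[0,1]$, and equals $1$ on $[2,\infty)$. The function $\psi\ge0$ vanishes exactly on $[r_1,t_*-r_1]$. The function $\Lambda\ge1$ equals $1$ for $t\le4/3$, and a large constant depending on $\eta$ on $[1.35,t_*-1.35]$. Call the resulting metric $g$, and put
\[
\Gamma=ZV\ge\Lambda|x|\chi+\psi,\qquad
\cK=\{\Gamma=0\}=\{|x|\le\varrho(t),\ r_1\le t\le t_*-r_1\}.
\]
The factor $e^{2V}$ does not affect rays while they are in $\cK$. Along a ray, the momentum $P=g(Z,\dot\gamma)$ satisfies $\dot P=\frac12\mathcal L_Zg(\dot\gamma,\dot\gamma)$. By (\ref{error}),
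\begin{equation}\label{point}
\dot P\ge\tfrac34\Gamma
\end{equation}
except in the letters and in the parts $|x|\le2\varrho_1$ of the switches and joints.

\medskip
Step 4. Write $x=(x_1,x')$. By Lemma \ref{embed}, the box $r_1/4\le t\le t_*-r_1/4$, $|x_1|,|x'|\le2\varrho_0$, embeds in $\R^d$ with $g=e^{2\phi}e$. By the disc theorem \cite{Pa}, a compactly supported diffeomorphism of $\R^d$ takes the box to a sector of a spherical shell and takes $Z$ to the radial field. Thus $Z$ extends to $\R^d$ with a single zero. The complement of the zero is identified with $S^n\times\R$, with $Z=\p_{x_1}$.

We have $\mathcal L_Ze>0$ near infinity. The same holds near the zero, where the linearization of $Z$ is the identity. So the condition $\mathcal L_Z(e^{2\phi}e)>0$ reads $Z\phi>h$, with $h$ continuous and negative for large $|x_1|$. Choose a nondecreasing $\phi_0(x_1)$, locally constant for large $|x_1|$, with $\phi_0'>h$. Over $|x_1|\le2\varrho_0$, glue $\phi$ to $\phi_0$ near the lateral boundary of the box by a partition of unity independent of $x_1$. On $\varrho_0\le\pm x_1\le2\varrho_0$, interpolate by a monotone cutoff to $\phi_0\pm C$, with $C$ large. Both operations preserve $Z\phi>h$.

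We have extended $g$ to a conformally Euclidean metric on $\R^d$, with $\mathcal L_Zg>0$ outside the tube $\{|x|\le\varrho_0,\ r_1/2\le t\le t_*-r_1/2\}$. Outside that tube we define $\Gamma>0$ to be the least eigenvalue of $\frac12\mathcal L_Zg$, so that (\ref{point}) persists. After a dilation and multiplication by a constant, $g=c^{-2}e$ for a wave speed $c$.

\subsection{The momentum inequality}

A ray which crosses $t=1$ as a great circle $z\in B$ stays in $\cK$ and reaches $t=t_*-1$ as the circle $\Psi(z)$. Such a segment, in either direction, is called a \emph{transit}. The \emph{gain} of a segment of a ray is the integral of $\Gamma$ over it.

\begin{lem}\label{momentum}
Between two consecutive transits, $P$ increases by at least half the gain. On any segment which meets no transit, the same holds up to an additive constant. Just before a transit of initial amplitude $a\gtrsim\delta$, a ray gains $\gtrsim a$ in $1/2\le t\le3/4$.
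\end{lem}

\begin{proof}
The implied constants below are independent of $\Psi$ and of the parameters after $\eta$ in (\ref{order}). On $[1/2,4/3]$ they are independent of $\eta$ too.

Away from the caps $|\nabla V|\lesssim|x|$, so away from the caps and letters $|\ddot x|\lesssim a$. Hence $a$ changes by a bounded factor in a bounded time, and the integral of $|x|$ over a time interval of fixed length is $\gtrsim a$. A letter changes $a$ by $O(\epsilon_0)$ in addition. We get the following fact, which includes the last assertion of the lemma.

\smallskip
($*$) A ray crossing an interval of length $1/10$ on which $\varrho\le\varrho_i$ has either $a\lesssim\varrho_i$, or $a\ge\varrho_i$ and gain $\gtrsim a$.
\smallskip

A \emph{passage} through a cylinder $\{t\in I,\ |x|\le\varrho_0\}$ is a maximal segment of the ray in it. Since accelerations are bounded, a passage either has $|\dot t|\gtrsim1$ throughout or lasts a time $O(\varrho_0)$. So a passage which gets to a fixed distance from the ends either crosses from end to end or has an endpoint on the side $|x|=\varrho_0$. In the latter case, if it reaches $|x|\le\varrho_0/2$, it gains $\gtrsim\varrho_0^2$. This exceeds by far all the losses below, which are $O(\varrho_1)$ or $O(\epsilon_0)$. By (\ref{point}) it is enough to examine crossings of three kinds of cylinders.

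\emph{Switches.} Let $I=[1/2,4/3]$. If the crossing does not overlap a transit, then $a\gtrsim\rad B\gg\varrho_4$. By ($*$) the gain is $\gtrsim a$, and by (\ref{error}) the loss is $O(\eta a)$. If it overlaps a transit, the switch lies within the transit.

\emph{Joints.} Let $I$ be centered at the joint and have length $2/5$. If the second alternative of ($*$) holds with $i=2$, the gain is $\gtrsim a$ and the loss in (\ref{error}) is $O(\varrho_1a)$. Otherwise the ray crosses the joint inside $\cK$. On both sides $P$ is the momentum of $Z_1+Z'$, so $P$ is unchanged across the joint, apart from the effect of a letter. In either case $P$ increases by at least $\frac23$ of the gain, minus a multiple of the size of the letter in the joint, if there is one.

\emph{Blocks.} Let $I$ be the run of a block. By the previous case, $P$ increases by at least $\frac23$ of the gain, minus $O(\epsilon_0)$. If the second alternative of ($*$) holds at the first waist, the gain is $\gtrsim\varrho_3\gg\epsilon_0$. Otherwise the ray leaves that waist as a circle in $B'$ and reaches the other waist inside $\cK$. Unless it is in transit, it arrives as the same circle, with the same $P$.

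The additive constant accounts for incomplete passages at the ends of a segment.
\end{proof}

\section{The group of realizable transformations}\label{sec-group}

A \emph{continuous family in $G$} is a product of blocks of fixed lengths whose letters vary continuously in $C^\infty$. A \emph{$G$-isotopy} is an isotopy compactly supported in $B$ which is a continuous family in $G$ on each interval of a finite partition. Means are taken with respect to the symplectic volume.

\subsection{Approximation}

\begin{lem}\label{dense}
Let $O\subset B$ be open and connected. The initial Hamiltonians of $G$-isotopies supported in $O$ approximate every function of mean zero in $C_c^\infty(O)$. Every time dependent Hamiltonian of mean zero, compactly supported in $O$, is approximated in any $C^k$, uniformly in time, by Hamiltonians of $G$-isotopies supported in $O$.
\end{lem}

\begin{proof}
The initial Hamiltonians form a vector space. By the Hahn--Banach theorem, the first assertion follows if every distribution $u$ on $O$ which annihilates this space is constant.

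Let $H,H',H''$ be Hamiltonians of twists such that $\supp H\cap\supp H'\cap\overline{B'}\subset O$. For small $\lambda$, and then small $s$, the double commutator
\[
\big[\exp\lambda H'',[\exp\lambda H',\exp s\lambda^{-2}H]\big]
\]
is a block supported in $O$. Letting $\lambda\to0$, we see that $u$ annihilates $\{H'',\{H',H\}\}$. Rotations permute the twists. So we may average $u$ over small rotations and assume it smooth near a given $z\in O$.

Take points $q,q'$ on $z$ at distance $\pi/2$. Write the Jacobi fields along $z$ as $\xi\cos t+\xi'\sin t$, with $t=0$ at $q$. This gives coordinates near $z$, symplectic at $z$, in which $u_q=|\xi|^2$ and $u_{q'}=|\xi'|^2$ up to third order. Let $H=k(u_q/\epsilon^2)$ and $H'=k(u_{q'}/\epsilon^2)$, with $k\ge0$, $k\ne0$. If $f$ vanishes to second order at $z$, rescaling and integration by parts give
\[
\lim_{\epsilon\to0}\epsilon^{-2n}\int f\,\{H',H\}=C\sum_i\p_{\xi_i}\p_{\xi'_i}f(z),\qquad C\ne0 .
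\]
Let $q''$ be at distance $1/20$ from $z(t)$ in a unit normal direction $\omega$, where $0<t<\pi/2$. Put $v=u_{q''}-u_{q''}(z)$, and take $H''=v^3$ near $z$. With $f=\{H'',u\}=3v^2\{v,u\}$ we obtain $\{v,u\}\,\nabla_\xi v\cdot\nabla_{\xi'}v=0$ at $z$. But $dv(z)$ is a nonzero multiple of $\langle\omega,\xi\cos t+\xi'\sin t\rangle$. Hence $\{v,u\}(z)=0$ for a spanning set of differentials $dv(z)$, and $du(z)=0$.

For the second assertion, approximate the Hamiltonian by a piecewise constant one whose values are initial Hamiltonians. Then concatenate many short initial pieces of the corresponding isotopies.
\end{proof}

\subsection{Exact cutoffs}

\begin{lem}\label{germ}
Let $w$ be a small letter or any composition of twists and rotations, and let $z,w(z)\in B$. Then $w$ coincides near $z$ with an element of $G$. If the factors of $w$ vary slightly and continuously, this holds on a fixed neighborhood of $z$ with a continuous family in $G$.
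\end{lem}

\begin{proof}
Let $w=\exp k(v)$ be a small letter. The function $v$ is analytic and not constant, so Lemma \ref{dense} gives $f\in G$ with $v(f(z))\ne v(z)$. Multiplying $k$ by a fixed cutoff, we leave $w$ unchanged near $z$ and make it trivial near $f(z)$. Then $w=(wf^{-1}w^{-1})f$ near $z$. The conjugate of a block by a sufficiently small letter is a block, so the right side lies in $G$.

A rotation near the identity is a product of small letters $\exp(\lambda_ip_{Y_i})$. Any rotation with $z,w(z)\in B$ is joined to the identity by rotations keeping $z$ in $B$, since the stabilizer of $z$ is connected. Subdividing this path proves the claim for rotations. A twist is a product of small twists, whose intermediate images may leave $B$. Between the factors insert a rotation which brings the moving point back to $B$, together with its inverse. Since rotations conjugate twists to twists, this reduces the general case to the two cases already treated. Small variations of the factors contribute only small letters.
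\end{proof}

Call an isotopy $w_s$ \emph{admissible} on an open subset of $B$ if, locally on that set and for $s$ close to any $s_0$ on either side, the map $w_sw_{s_0}^{-1}$ coincides with a continuous family in $G$. This is a local property. It is preserved by products, inverses, conjugation by $\rho$, and conjugation by the maps of Lemma \ref{germ}.

\begin{prop}\label{cut}
Let $C\subset O$, with $C$ compact and $O$ open. Let $I_\lambda$, $0\le\lambda\le1$, be a path of rotations from the identity, with $I_\lambda(\overline O)\subset B$. Let $w_s$ be admissible near $\bigcup_\lambda I_\lambda(\overline O)$ and trivial near $I_1(\overline O)$, with $w_s(C)\subset O$. Let $N$ be an open neighborhood of $\bigcup_\lambda I_\lambda^{-1}(\supp w)$.
\begin{enumerate}
\item The isotopy $w_s$ agrees near $C$ with a $G$-isotopy supported in $O\cap N$, whose Hamiltonian has mean zero.
\item Suppose that $(O\cap N)\setminus C$ is connected. Let $H_s$ have mean zero, have compact support in $O\cap N$, and equal the Hamiltonian of $w_s$ near $w_s(C)$. Then the Hamiltonian in (1) can be taken arbitrarily close to $H_s$ in any $C^k$.
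\end{enumerate}
\end{prop}

\begin{proof}
For (1), by compactness and concatenation, it suffices to treat small $s$. Cut off the Hamiltonian of $I_\lambda$ inside $B$, away from the sets $I_\lambda(\overline O)$, so that it has mean zero. Write it as a sum of functions of mean zero supported in tiny balls. The Trotter formula and Lemma \ref{dense} give $f_1,\dots,f_m\in G$ with tiny supports, whose partial products $g_i=f_i\cdots f_1$ follow the cut off isotopy uniformly closely. In particular $g_m^{-1}w_sg_m$ is trivial near $C$. With $g_0$ the identity, we get near $C$
\[
w_s=\prod_{i=1}^m(g_{i-1}^{-1}w_sg_{i-1})(g_i^{-1}w_s^{-1}g_i)
=\prod_{i=1}^m g_{i-1}^{-1}\,(w_sf_i^{-1}w_s^{-1}f_i)\,g_{i-1}.
\]
For small $s$ the $i$th factor is supported near the tiny set $g_{i-1}^{-1}(\supp f_i)$, and it is trivial unless $\supp f_i$ meets $\supp w$. Keep only the nontrivial factors whose supports come close to $C$. Their product still agrees with $w_s$ near $C$, and it is supported in $O\cap N$. For each of them, $w_s$ coincides on $\supp f_i$ with a continuous family in $G$, so the factor is a $G$-isotopy. Its Hamiltonian is the difference of a function and its pullback by a compactly supported symplectic map, so it has mean zero.

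For (2), let $v_s$ be given by (1) and let $v'_s$ be generated by $H_s$. The Hamiltonian of $v_s^{-1}v_s'$ has mean zero and compact support in $(O\cap N)\setminus C$. Approximate it by Lemma \ref{dense} and compose with $v_s$.
\end{proof}

Put $B_0=\{|y|,|p|<10\delta\}$. Since $\delta\ll\rad B$, the proposition applies, for every $O\subset B_0$, to admissible isotopies supported in $|p|<10\delta$. It also applies to paths of rotations. Indeed, a short such path is a product of paths $\exp(\lambda_i(s)p_{Y_i})$, and $p_{Y_i}$ may be replaced by a function $k(p_{Y_i})$ which equals it on $B_0$ and vanishes on a rotated copy of $\overline{B_0}$. Consequently the twists about $o$ and the rotations used below agree with elements of $G$ on the compact sets involved, and they conjugate $G$-isotopies to $G$-isotopies.

\section{Pairing the rays}\label{sec-pair}

\subsection{The caps and the round trip}

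Choose $\varrho_4\gg\nu\gg\theta\gg r$, and put $\sigma=\nu r/(4n)$ and $r_1=\sigma/200$. Constants denoted by $l,l',l_1,l_2$ are independent of $\theta$ and $r$.

Choose the profile of the caps with $\theta\le b\le1$. We take $b=1$ near $t=r$, and $b=\theta$ on $(0,1/4]$ outside a very thin neighborhood of $r$. Thus each cap contains a round \emph{shell} at $t=r$. For a ray of angular momentum $\mu$, let $\alpha(\mu)$ be the integral of (\ref{clairaut}) from the turning point to $t=\pi/2$, and let $\alpha_1(\mu)$ be the integral from $r$ to $\pi/2$. Then $\alpha$ is close to $\pi\theta/2$, with small relative error, for $\sin r_1\le\mu\le7r$. Also $\alpha_1=O(\nu\theta)$ for $\mu\le4\nu r$. Put
\[
\cA=\{\sigma/100<|p|<6r\}.
\]

We use two twists about $o$. The twist $A$ is supported in $|p|<7r$, has angle $\alpha$ on $\cA$, and has angle in $[0,2\theta]$ everywhere. The twist $\Theta$ has angle $-\alpha_1$ for $|p|\le3\nu r$, cut off to zero for $|p|\ge4\nu r$. Set
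\[
D=(A\Theta)^2,\qquad\tau=D^2 .
\]
On $\cA$ the angle of $D$ lies in $[2\theta,4\theta]$. A circle in $\cA$ with $|y|\le\varrho_4/2$ is reflected by a cap, inside $\cK$, according to $A^2$.

We shall place two disjoint families of tiny balls in the shells, with centers at mutual distances at least $50\theta$ in each cap. In configuration $i\in\{1,2\}$, every ball of the $i$th family carries a copy of one weak radial lens, and the other balls are round. The lens depends on $s\in[0,2]$. It is absent for $s\le1$, and for $s\ge1$ it is given by Lemma \ref{lens} for the function $(s-1)k$, with $k\ne0$.

On $\cA$ the reflection in the left or right cap then has the form $A\Phi_i^{\rm L}A$ or $A\Phi_i^{\rm R}A$. If the balls are small, one reflection meets at most one ball, once. So locally $\Phi_i^{\rm L}$ and $\Phi_i^{\rm R}$ are the twist of one lens, conjugated by the twist about $o$ which takes the circle followed in the shell to the turning point. By Lemma \ref{germ} they are admissible on $\cA$. They are trivial for $|p|\ge2r$.

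The transit map will have the form
\begin{equation}\label{psi}
\Psi=A^{-1}\Xi^{-1}DE\,\Xi A^{-1},\qquad\Xi\rho=\rho\,\Xi .
\end{equation}
Represent a circle $z$ arriving at a cap by $\Xi Az$, and put $\tilde\Phi=\Xi\Phi\Xi^{-1}$. A round trip is then given by
\begin{equation}\label{trip}
E^*D\,\tilde\Phi_i^{\rm R}DE\,\tilde\Phi_i^{\rm L}=w_i\tau,\qquad
w_i=E^*\,(D\tilde\Phi_i^{\rm R}D^{-1})\,(\tau E\tilde\Phi_i^{\rm L}\tau^{-1}).
\end{equation}

The map $\Xi$ will be fixed, while $E=E_s$ and the lens will depend on a parameter $\kappa$ tending to $0$ along a sequence. We call such an isotopy \emph{thin} if its Hamiltonian satisfies $|\p^\beta H_s|\le C_\beta\kappa^{2-|\beta|}$ for all $\beta$. Rescaling by $\kappa$ shows that it differs from the identity by a map with derivatives $O(\kappa^{1-|\beta|})$. So thin isotopies move points by $O(\kappa)$, and thinness is preserved by products, inverses and conjugation by fixed maps. The radius of the balls is chosen after $\kappa$. We then take $k$ so small that the $\Phi$'s are thin and the lenses are $O(\kappa)$ in $C^2$.

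By an \emph{orbit} we mean a maximal segment of a $\tau$-orbit in $\{|y|\le\varrho_4/2,\ \sigma/50<|p|<5r\}$. The functions $|p|,p_1,\dots,p_n$ are constant on orbits, and we call them \emph{labels}. Let $w$ be thin and supported in $|y|\le l\theta$. A trajectory of $w\tau$ crosses this region in a bounded number of steps, so it arrives along one orbit and leaves along a nearby one. This defines the \emph{scattering map} of $w$. Let $S_i$ be that of $w_i$. Reversal of rays gives $S_i^*=S_i$.

\begin{prop}\label{pair}
There exist $\Xi\in G$, a thin $G$-isotopy $E_s$, and two nonempty families of balls, all located in a region $|y|\le l\theta$, with the following properties. The map $\Xi$ is independent of $\kappa$, commutes with $\rho$, and is supported in $\sigma/4\le|p|\le5r$. The isotopy $E_s$ is supported in $|p|\le3r$. For small $\kappa$ and $1\le s\le2$:
\begin{enumerate}
\item[(a)] a ray with $|p|\le\sigma/5$ and $|y|\le\varrho_4/2$ which starts outward from $t=r/2$ in one cap reaches $t=r/2$ in the other with the same unit vector in both configurations;
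\item[(b)] $S_1=S_2$.
\end{enumerate}
\end{prop}

The proof occupies the rest of this section.

\subsection{One pair of balls}\label{sec-first}

Let the first family be one ball centered at $(r,e_0)$ in the left cap, and let the second be its mirror image in the right cap. Take $\Xi$ to be the identity.

For $r\le t\le\pi/2$, let $Q_t$ be a twist about $o$ whose angle, for $|p|\le3\nu r$, is the angle swept by a great circle between the sphere of radius $t$ and the equator. This angle is $O(\nu)$, and we cut it off for $|p|\ge4\nu r$. Let $\iota_t$ be the translation of $S^d$ along $\gamma_0$ by $\pi-2t$. It takes the unit vector at $(t,e_0)$ with tangential momentum $p$ to the one at $(\pi-t,e_0)$ with the same $p$. Therefore
\[
U_t=Q_t\,\iota_t\,Q_t
\]
fixes the disc $\{y=e_0,\ |p|\le3\nu r\}$ pointwise. Moreover $U_{\pi/2}$ is the identity. Let $t$ decrease from $\pi/2$ to $r$ as $s$ goes from $0$ to $1$, and keep $t=r$ afterwards. Since $\nu\ll\delta$, Proposition \ref{cut} lets us replace each of the three factors, along the images of the disc, by a $G$-isotopy supported in $B_0$.

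The differential of the Hamiltonian of $U$ vanishes on the disc, so the Hamiltonian is constant there. Composing with a twist isotopy whose Hamiltonian is constant near the disc, we make that constant zero. The Hamiltonian is now $O(|y|^2)$. Cut it off to $|y|\le\kappa$, $|p|<2\nu r$, and correct its mean by $O(\kappa^2)$ times a fixed bump function. The result is thin. Apply Proposition \ref{cut}(2) with
\[
C=\{y=e_0,\ |p|\le\nu r\},\qquad O=\{|y|<\theta,\ |p|<2\nu r\},
\]
and with an error at most $\kappa^2$ in $C^{[1/\kappa]}$. We obtain a thin $G$-isotopy $\tilde U_s$ which equals $U_r$ near $C$ for $s\ge1$.

Set $E=(A\Theta)^{-1}\tilde U(A\Theta)$, so that $\Psi=\Theta\tilde U\Theta$. Consider a ray with $|p|\le\nu r$ which leaves a small neighborhood of the left ball outward, along a circle $\gamma$. Its position and momentum at $t=r$ are $Q_r^{-1}\gamma$, so it enters the tube as $\Theta^{-1}Q_r^{-1}\gamma$. It reaches $t=r$ in the right cap with the data $U_rQ_r^{-1}\gamma=Q_r\iota_r\gamma$. In other words, it follows the circle $\iota_r\gamma$ in the right shell.

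The isometry $\iota_r$ takes one ball to the other and conjugates their lenses. Hence it makes no difference which of the two balls carries the lens. By reversal the same holds from right to left. This proves (a), and it proves $S_1=S_2$ on orbits with $|p|\le3n\sigma$.

\subsection{Moving a copy}

The next lemma places a copy of a configuration so that, for one set of directions, it lies exactly downstream of the original.

\begin{lem}\label{copy}
Let $1\le j\le n$, $l\le l'$ and $\cW=\{|y|\le l\theta,\ |p|\le3r\}$. There are a rotation $R$ generated by $Z_j$, an integer $m>0$, and $\Xi'\in G$ commuting with $\rho$ and supported in
\[
\{y_j>l\theta,\ |y|=O(\theta),\ |p_j|>\sigma/4,\ |p|<5r\},
\]
such that $T=\Xi'R$ has the following properties:
\begin{enumerate}
\item $R\cW$ and $T\cW$ lie in $\{y_j>(l'+50)\theta,\ |y|=O(\theta)\}$;
\item on $\cW$, the map $T$ changes each label by at most $\sigma/(4n)$;
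\item $T=\tau^m$ on $\cW\cap\{p_j\ge3\sigma/4\}$;
\item for $z,z'\in\cW\cap\cA$ and $|k|\theta\le\varrho_4$, we have $D^kz=z'$ if and only if $D^kTz=Tz'$.
\end{enumerate}
\end{lem}

\begin{proof}
Step 1. Put $\lambda=(l+l'+100)\theta$ and $R=\exp(\lambda p_j)$. Let $h$ be the Hamiltonian of a twist about $o$, supported in $|p|<7r$, such that $\exp h=\tau$ and $\theta|p|\le h\le8\theta|p|$ on $\cA$. Choose $m$, independent of $\theta$ and $r$, with $m\theta\sigma\ge24r\lambda$. Set
\[
H=mh-\lambda p_j,\qquad H^+=\chi_+(p_j/\sigma)H,
\]
where $\chi_+$ is nondecreasing, equals $0$ below $1/2$, and equals $1$ above $2/3$. Both functions are $D$-invariant.

The flow of $H^+$ preserves $|p|$ and $p_j$. In unit time it moves $y$ by $O(\theta)$ and the other labels by $O(\theta r)$. Up to $O(\theta^2)$, the velocity of $y_j$ is
\[
\chi_+\cdot\big(mh'(|p|)\,p_j/|p|-\lambda\big)+\sigma^{-1}\chi_+'H\ge0 .
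\]
So $(\exp H^+)R$ has properties (1)--(4). We must approximate $\exp H^+$ in $G$ while keeping (3) and (4) exact.

Choose $k_0$ so that $k_0\theta$ exceeds the diameters, in $y$, of $\cW$ and $(\exp H^+)R\cW$. Choose $l_1$ so that
\[
X=\{y_j>(l'+95)\theta,\ |y|<l_1\theta,\ |p|<7r/2\}
\]
contains $D^k(\exp sH^+)R(\cW\cap\{p_j\ge\sigma/4\})$ for $0\le k\le k_0$ and $0\le s\le1$. Let $\mathcal Z$ be the slab $l'+10<y_j/\theta<l'+90$. Choose $k_1$ so that $D^{-k_1}(X\cap\{p_j\ge\sigma/4\})$ lies in $y_j<l'\theta$. Then choose $l_2$ so that the first $k_1+1$ backward iterates of this set lie in $|y|\le l_2\theta/2$.

\medskip
Step 2. The flow of $H$ is a product of a twist isotopy and a path of rotations. So for small $s$, Proposition \ref{cut} gives a $G$-isotopy $v_s$ supported in $y_j>(l'+49)\theta$ which agrees with $\exp sH$ on
\[
\{y_j\ge(l'+50)\theta,\ |y|\le\delta,\ |p|\le8r\}.
\]
Within $|y|\le\delta/2$, the commutator $v_sDv_s^{-1}D^{-1}$ is supported in $|p|<7r$ and in the middle half of $\mathcal Z$. Apply Proposition \ref{cut}(1) to it, with
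\[
C=\{p_j\ge3\sigma/4,\ |y|\le l_2\theta,\ |p|\le4r\},\qquad
O=\{p_j>\sigma/4,\ |y|<2l_2\theta,\ |p|<5r\}.
\]
For $I_\lambda$ use the rotations of the $(o,e_j)$-plane, by angles up to $8r$, which increase $p_j$. They move $y$ by only $O(r)\ll\theta$. We get a $G$-isotopy $v'_s$ supported in $O\cap\mathcal Z$ which agrees with the commutator near $C$. Define, with $k$ increasing from left to right,
\[
\Pi_s=\prod_{k=0}^{k_1}D^kv'_sD^{-k}.
\]
The factors with $k=0$ and $k=k_1+1$ are trivial near $X$. Hence $D\Pi_sD^{-1}=\Pi_s$ on $X$ for small $s$. Near $X\cap\{p_j\ge3\sigma/4\}$ the product telescopes:
\[
\Pi_s=v_s\,D^{k_1+1}v_s^{-1}D^{-k_1-1}=\exp sH .
\]

\medskip
Step 3. Let $H'$ be the initial Hamiltonian of $v'_s$. That of $\Pi_s$ on $X$ is the sum of $H'$ along $D$-orbits. Let $\Delta$ be $H^+$ minus this sum, on the $D$-orbit segments through a neighborhood of $\overline X$. It is $D$-invariant, and it vanishes near $\{p_j\le\sigma/4\}$ and near $\{p_j\ge3\sigma/4\}$.

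Let $\beta(y_j)$ pass from $0$ to $1$ in the middle of $\mathcal Z$. Then $(\beta-\beta\circ D^{-1})\Delta$ has sum $\Delta$ along these segments. Modify it away from the segments through $\overline X$, so that it has mean zero and compact support in the connected set $(O\cap\mathcal Z)\setminus C$. By Lemma \ref{dense} it is approximated by the initial Hamiltonian of a $G$-isotopy supported there. Multiply $v'_s$ by this isotopy. The conclusions of Step 2 remain true, and now the initial Hamiltonian of $\Pi_s$ is as close as we like to $H^+$ in $C^2(X)$.

For large $N$, the iterates of $\Pi_{1/N}$ follow the flow of $H^+$ on the compact sets in Step 1. Put $\Xi^+=(\Pi_{1/N})^N$ and $\Xi'=\Xi^+\rho\,\Xi^+\rho$. The two factors are supported in $\pm p_j>\sigma/4$, so $\Xi'$ commutes with $\rho$. Properties (1)--(3) follow. On $\cW\cap\{p_j\ge\sigma/4\}$ we have $TD^k=D^kT$ for $0\le k\le k_0$. This gives (4) there, since we may exchange $z$ and $z'$, and $|k|>k_0$ is impossible on either side. The case $p_j\le-\sigma/4$ follows by applying $\rho$. For $|p_j|\le\sigma/4$ we have $T=R$.
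\end{proof}

\subsection{Proof of Proposition \ref{pair}}

We construct configurations for $j=0,\dots,n$ with all the required properties, except that $S_1=S_2$ is asserted only for orbits outside
\[
\mathcal B_j=\big\{|p|\ge(3n-j)\sigma,\ \ |p_i|\le(1+j/n)\sigma\ \text{ for }1\le i\le j\big\}.
\]
At stage $j$, the isotopies $E$ and $\tilde\Phi$ are supported in $|p|\le(2+j/n)r$. Stage $0$ is Section \ref{sec-first}. Stage $n$ proves the proposition. Indeed, $|p|^2=(1+O(\theta))\sum p_i^2$ where $|y|=O(\theta)$, and $2n>2\sqrt n$. So no orbit in $\mathcal B_n$ meets the supports.

Suppose that stage $j-1$ is given. Choose $l$ so that the balls, $\Xi$, $E$ and the factors in (\ref{trip}) are supported in $|y|<(l-10)\theta$.

\medskip
Step 1. We realize $S_1^{-1}$ for $p_j\ge\sigma/2$. On $\{p_j>\sigma/5\}$ put
\[
\Omega=w_1(\tau w_1\tau^{-1})\cdots(\tau^Nw_1\tau^{-N}),
\]
with $N$ large and fixed. Along the orbits, until well past $\cW$, we have $w_1\tau\,\Omega=\Omega\tau$. Before $\cW$ the map $\Omega$ is the identity, and after $\cW$ it induces $S_1$. Put $\bar w=\Omega^{-1}w_1^{-1}\Omega$. Then $\bar w\tau=\Omega^{-1}\tau\Omega$, so the scattering map of $\bar w$ is $S_1^{-1}$. The isotopy $\bar w$ is thin, admissible, and supported in $\cW$. Conjugating by a power of $\tau$, which does not change the scattering map, we move its support into a region
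\[
\{y_j>(l+20)\theta,\ |y|<(l'-20)\theta\}.
\]

Apply Proposition \ref{cut}(2) to this isotopy, with the rotations $I_\lambda$ used in Lemma \ref{copy} and
\[
C=\{p_j\ge\sigma/2,\ |y|\le\varrho_4,\ |p|\le(2+\tfrac{j-1}n)r+\sigma\}.
\]
Take for $O$ a slight enlargement of $C$, and for $N$ a $\theta$-neighborhood of the region above. For $H_s$ take the Hamiltonian times a fixed cutoff, with its mean corrected by $O(\kappa^2)$. We obtain a thin $G$-isotopy $E'$ supported in $O\cap N$. For every $s$, its scattering map is $S_1^{-1}$ on the orbits in the interior of $C$, away from its boundary.

\medskip
Step 2. Take $R$, $\Xi'$ and $T$ from Lemma \ref{copy}. The new first family of balls consists of the old first family and the image under $R$ of the old second family. The new second family is defined with the roles exchanged. Set
\[
\Xi_{\rm new}=\Xi'\,\Xi\,(R\,\Xi R^{-1}),\qquad E_{\rm new}=E\,E'\,(TET^{-1}).
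\]
On $|y|\le l\theta$ we have $\Xi_{\rm new}=\Xi$ and $\Xi_{\rm new}R=T\Xi$. By Lemma \ref{copy}(4), the new maps in (\ref{trip}) are therefore
\[
w_{1,\rm new}=w_1\,w'\,(Tw_2T^{-1}),\qquad w_{2,\rm new}=w_2\,w'\,(Tw_1T^{-1}),\qquad w'=E'^*\,\tau E'\tau^{-1}.
\]
In each product the three factors are supported in three separated slabs of $y_j$, in increasing order. An orbit meets these slabs one after another. So each new scattering map is a composition of the scattering maps of its factors, in an order which is the same for both configurations.

For $|p|\le\sigma/5$ the maps $\Xi_{\rm new}$ and $E'$ are trivial and $T=R$. There the new configuration is a disjoint union of two copies of the old one, so (a) persists.

\medskip
Step 3. Consider an orbit outside $\mathcal B_j$. If it passes near neither $\supp w_i$ nor $T(\supp w_i)$, the two configurations treat it alike. Otherwise there are three cases.

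If $p_j>\sigma$, then $Tw_iT^{-1}=\tau^mw_i\tau^{-m}$ near the orbit, by Lemma \ref{copy}(2) and (3). This factor has scattering map $S_i$, and $w'$ has scattering map $S_1^{-1}$. The two new scattering maps agree by (\ref{swap}).

If $p_j<-\sigma$, they agree by reversal of rays.

If $|p_j|\le\sigma$, the labels of the orbit violate one of the inequalities defining $\mathcal B_{j-1}$ by at least $\sigma/n$. Thin maps change labels by $O(\kappa)$, and $T$ changes them by at most $\sigma/(4n)$. So near this orbit $w_1$ and $w_2$ have the same scattering map, and so do $Tw_1T^{-1}$ and $Tw_2T^{-1}$. The factor $w'$ is common to both configurations, and the new scattering maps agree again. This completes the induction. \qed

\section{Proof of Theorem \ref{main}}\label{sec-final}

We divide the argument into five steps.

\medskip
Step 1. We define the speeds. Put $\Xi_\pm=A^{\pm1}\Xi A^{\mp1}$. Then (\ref{psi}) reads $\Psi=\Xi_-^{-1}\Theta^2(AEA^{-1})\Xi_+$, and every factor except $\Theta^2$ lies in $G$. By Proposition \ref{cut}(2) there is $\Theta'\in G$ which equals $\Theta^2$ on $\{|y|,|p|\le\delta\}$ and is uniformly close to a map supported in $|p|<r$. In particular $\Theta'$ changes $p_1$ by $O(r)$. Let
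\[
\Psi_s=\Xi_-^{-1}\,\Theta'\,(AE_sA^{-1})\,\Xi_+ .
\]
For $s$ in some interval $[1,s_1]$, $s_1>1$, this is a continuous family in $G$. Build the medium of Section \ref{sec-speed} for $\Psi_s$, with the same tube and the same exterior for all these $s$. Then insert the lenses of configuration $i$ in the caps. We get wave speeds $c_{1,s}$ and $c_{2,s}$, continuous in $s$ with values in $C^\infty$. They coincide for $s=1$ and differ for $s>1$. We show that they are non-trapping and have the same lens relation if $\kappa$ is small.

\medskip
Step 2. Suppose that a ray of one of these speeds stays in a compact set for all positive times. Then $P$ is bounded along it. Assume first that it makes infinitely many transits. Let $z_k$ and $z_k'$ be the circles at the start and at the end of the $k$th transit, and let $\Gamma_k$ be the gain between this transit and the next. Put $\hat z_k=\Xi_+z_k$ and $\hat z'_k=\Xi_-z'_k$.

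If $z_k$ lies in $\{|y|,|p|\le\delta/2\}$, then in either direction of travel
\begin{equation}\label{a1}
\hat z'_k=\Theta^2\hat z_k+O(\kappa).
\end{equation}
Otherwise the transit changes $p_1$ by $O(r)$, while $\Gamma_{k-1}\gtrsim\delta\gg r$ by Lemma \ref{momentum}. In both cases
\begin{equation}\label{a2}
p_1(\hat z'_k)\ge p_1(\hat z_k)-\tfrac14\Gamma_{k-1}-O(\kappa).
\end{equation}
We claim also that
\begin{equation}\label{a3}
p_1(\hat z_{k+1})\ge p_1(\hat z'_k)+\tfrac12\Gamma_k-O(\kappa).
\end{equation}
If $z'_k\in\supp\Xi_-$ or $z_{k+1}\in\supp\Xi_+$, the two transits are separated by a single reflection inside $\cK$. Then $\Gamma_k=0$ and $\hat z_{k+1}=A^2\hat z'_k+O(\kappa)$, because $\Xi_+A^2=A^2\Xi_-$. Otherwise the hats may be dropped, and we use Lemma \ref{momentum}, since $P=p_1$ at the ends of a transit. The balls contribute $O(\kappa)$. Indeed, a ray which meets a ball either comes directly from a transit or goes directly to one.

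\medskip
Step 3. There are $N$ and $\Gamma_*>0$, independent of $\kappa$, $s$ and the ray, such that for small $\kappa$
\begin{equation}\label{a4}
\Gamma_k+\dots+\Gamma_{k+N-1}\ge\Gamma_*\quad\text{for all }k .
\end{equation}
If not, we find longer and longer runs of transits, with $\kappa\to0$ and total gain tending to $0$. Apart from the lenses, the two ends of the tube do not depend on $\kappa$. Along a subsequence, the segments between transits converge to rays which stay in $\cK$.

The spheres $t=\text{const}$ in a cap are strictly convex. So each limit ray turns once, at some $t\ge r_1$, and returns to $t=1$ with amplitude $O(\varrho_4)$. The reflection advances the circle by the angle $2\alpha(|p|)$, and this angle is $O(\varrho_4)$ because the ray stays in $\cK$. Combine this with (\ref{a1}) and the two cases in the proof of (\ref{a3}). The limits of the $\hat z_k$ form an infinite sequence with constant $|p|\ge\sin r_1$, which advances along a geodesic of $S^n$ by a constant small step. The step is positive, since $\Theta^2$ removes at most $2\alpha_1<2\alpha$. This contradicts $|y|=O(\varrho_4)$ and proves (\ref{a4}).

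Fix $\kappa$ so small that $N$ times the errors in (\ref{a2}) and (\ref{a3}) is less than $\Gamma_*/8$. Then $p_1(\hat z_k)\to\infty$, which is absurd. So the ray makes finitely many transits.

\medskip
Step 4. From some time on the ray meets no transit and no ball. By Lemma \ref{momentum} its total gain is finite. A limit of its time translates is therefore a complete ray in $\cK$. By convexity, this ray does not stay in a cap. It must then cross $1/2\le t\le3/4$, or the mirror interval, with amplitude $O(\varrho_4)$. So it makes a transit. Since $B$ is open, the original ray makes infinitely many transits, a contradiction. Thus $c_{1,s}$ and $c_{2,s}$ are non-trapping.

\medskip
Step 5. Follow the rays of $c_{1,s}$ and $c_{2,s}$ from the same vector of $S_-\p M$. They can separate only in a ball, where $|p|\le2r$.

An encounter with a ball at which $|p|\ge\sigma/20$ belongs to a finite run of reflections inside $\cK$. The run begins and ends outside $|y|\le l\theta$ and is governed by (\ref{trip}). We treat it as a whole. By Proposition \ref{pair}(b), two rays which agree before it agree after it.

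Every other encounter has $|p|<\sigma/20$. It lies on a segment joining $t=r/2$ in one cap to $t=r/2$ in the other. By Proposition \ref{pair}(a), two rays which agree before this segment agree after it. Hence the two rays leave $M$ with the same vector, and $\Sigma(c_{1,s})=\Sigma(c_{2,s})$.

By the first variation formula, $\Sigma(c)$ determines $dL(c)$. So $L(c_{1,s})-L(c_{2,s})$ is constant on the connected set $S_-\p M$. It vanishes on short chords, where both speeds equal $1$, and therefore everywhere. Taking $c_0=c_{1,1}$ and $c_i^s=c_{i,\,1+s(s_1-1)}$ completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{Am} S. Amar, A simple manifold with no convex foliation in three dimensions and above, arXiv:2611.39351.

\bibitem{Ba} A. Banyaga, \emph{The Structure of Classical Diffeomorphism Groups}, Kluwer, 1997.

\bibitem{BZ14} G. Bao and H. Zhang, Sensitivity analysis of an inverse problem for the wave equation with caustics, J. Amer. Math. Soc. 27 (2014), 953--981.

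\bibitem{BZ17} G. Bao and H. Zhang, Stability for the lens rigidity problem, Arch. Ration. Mech. Anal. 225 (2017), 1127--1160; arXiv:1401.1019.

\bibitem{Be} A. L. Besse, \emph{Manifolds all of whose Geodesics are Closed}, Springer, 1978.

\bibitem{C91} C. Croke, Rigidity and the distance between boundary points, J. Differential Geom. 33 (1991), 445--464.

\bibitem{C14} C. Croke, Scattering rigidity with trapped geodesics, arXiv:1103.5511.

\bibitem{CK} C. Croke and B. Kleiner, Conjugacy and rigidity for manifolds with a parallel vector field, J. Differential Geom. 39 (1994), 659--680.

\bibitem{GM} M. Gerver and V. Markushevich, Determination of a seismic wave velocity from the travel-time curve, Geophys. J. R. Astr. Soc. 11 (1966), 165--173.

\bibitem{Gl} A. Glutsyuk, Density of thin film billiard reflection pseudogroup in Hamiltonian symplectomorphism pseudogroup, Israel J. Math. 258 (2023).

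\bibitem{He} G. Herglotz, \"Uber die Elastizit\"at der Erde bei Ber\"ucksichtigung ihrer variablen Dichte, Z. Math. Phys. 52 (1905), 275--299.

\bibitem{La} K. Lam, Simple manifolds need not admit strictly convex foliations, arXiv:2611.39358.

\bibitem{MR} R. G. Mukhometov and V. G. Romanov, On the problem of finding an isotropic Riemannian metric in an $n$-dimensional space, Dokl. Akad. Nauk SSSR 243 (1978), 41--44.

\bibitem{Pa} R. Palais, Extending diffeomorphisms, Proc. Amer. Math. Soc. 11 (1960), 274--277.

\bibitem{SU09} P. Stefanov and G. Uhlmann, Local lens rigidity with incomplete data for a class of non-simple Riemannian manifolds, J. Differential Geom. 82 (2009), 383--409.

\bibitem{SUV16} P. Stefanov, G. Uhlmann and A. Vasy, Boundary rigidity with partial data, J. Amer. Math. Soc. 29 (2016), 299--332.

\bibitem{SUV21} P. Stefanov, G. Uhlmann and A. Vasy, Local and global boundary rigidity and the geodesic X-ray transform in the normal gauge, Ann. of Math. 194 (2021), 1--95.

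\bibitem{Va} J. Vargo, A proof of lens rigidity in the category of analytic metrics, Math. Res. Lett. 16 (2009), 1057--1069.

\bibitem{WZ} E. Wiechert and K. Zoeppritz, \"Uber Erdbebenwellen, Nachr. K\"onigl. Ges. Wiss. G\"ottingen (1907), 415--549.

\end{thebibliography}
\end{document}
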